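\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1.03in]{geometry}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\roman*)},itemsep=0.3em}

\newcommand{\ddc}{dd^c}
\newcommand{\dbar}{\bar\partial}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\C}{\mathbb C}
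\newcommand{\B}{\mathbb B}
\newcommand{\cO}{\mathcal O}
\newcommand{\cI}{\mathcal I}
\newcommand{\bU}{\mathbf U}

\title[Equality in the complex Pr\'ekopa theorem]{Equality in the Complex Pr\'ekopa Theorem\\[0.3em] for Singular Fibrations\\[0.3em] and Uniqueness of Twisted KE Currents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the equality case of Berndtsson's complex Pr\'ekopa theorem for proper K\"ahler fibrations of normal spaces, with no symmetry or regularity assumption on the metric or on the fibres. This follows from a description of the curvature kernel of direct images twisted by arbitrary pseudoeffective line bundles. We deduce a Bando--Mabuchi theorem for big classes on normal compact K\"ahler spaces.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Uniqueness theorems for canonical K\"ahler metrics are often equality cases of convexity theorems. K\"ahler--Einstein metrics on a Fano manifold are unique modulo automorphisms by Bando--Mabuchi \cite{BM87}, and the convexity behind this is Berndtsson's complex Pr\'ekopa theorem \cite{Ber09,Ber15}. It says that if $(\phi_\tau)$ is a family of metrics on $-K_X$ that is psh in all variables, then
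\[
 F(\tau)=-\log\int_Xe^{-\phi_\tau}
\]
is subharmonic. This positivity persists for nontrivial families and for other line bundles \cite{Ber09,BP08,Cao17,PT18}. We study the directions in which it degenerates.

Berndtsson \cite[Theorem~1.2]{Ber15} showed that if $F$ is affine, then the currents $\ddc\phi_\tau$ are moved by the flow of a holomorphic vector field. He assumed that $X$ is projective with $-K_X$ semipositive and $H^{0,1}(X)=0$, and that $\phi$ is bounded and independent of $\operatorname{Im}\tau$. Bounded metrics on log Fano pairs were treated in \cite{BBEGZ19}. Recently Li--Sun--Wang--Zhou \cite[Theorem~A]{LSWZ26} proved the statement for every compact K\"ahler manifold $X$ and every subgeodesic with $e^{-\phi_\tau}$ integrable.

Their theorem concerns the product of a smooth $X$ with a strip, and the proof uses the invariance in $\operatorname{Im}\tau$ to bound $\dot\phi$ in $L^2$. Berndtsson had suggested, after his Theorem~1.2, that this invariance should be unnecessary, adding that a proof seemed to need more regularity. The general question is the following.

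\begin{problem}\label{prob}
Consider a proper K\"ahler family, possibly singular and over a base of any dimension, with an integrable psh metric on its relative anticanonical bundle. If $F$ is pluriharmonic, is the family, together with its metric, locally a product? If $\ddc F$ vanishes only along a holomorphic vector field, does this field lift?
\end{problem}

We answer both questions affirmatively. It is convenient to speak of measures. A \emph{semipositive measure} on a normal complex space $X$ is a locally finite measure $\mu$ that does not charge the singular locus and that, in the charts of $X_\reg$, equals $e^{-\phi}d\lambda$ with $\phi$ psh. Here $d\lambda$ is Lebesgue measure. We put $\Ric\mu=\ddc\phi$ on $X_\reg$. For instance, a psh metric on $-(K_X+\Delta)$, $\Delta\geq0$, defines such a measure when its volume is locally finite.

A holomorphic vector field $\xi$ is \emph{null} for a locally finite measure $\mu$ if there is a holomorphic function $f$, its \emph{divergence}, such that
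\begin{equation}\label{eq:null}
 \int(\xi\chi+f\chi)\,d\mu=0\qquad\text{for all }\chi\in C_c^\infty.
\end{equation}
Whenever $\Ric\mu$ is defined, this is equivalent to $\iota_\xi\Ric\mu=0$ (Lemma~\ref{lem:null}). The case $f=0$ means that the complex flow of $\xi$ preserves $\mu$.

A \emph{fibration} $p:X\to B$ is a proper surjective holomorphic map with connected fibres between connected normal spaces. It is \emph{locally of class $\mathcal C$} if every point of $B$ has a neighbourhood whose preimage admits a proper modification by a K\"ahler manifold. This holds if $X$ is K\"ahler or $p$ is projective. If $\omega_X$ is a K\"ahler form on $X$, we call $\xi$ \emph{Hamiltonian} if, locally over $B$, there is a smooth complex function $h$ with $\iota_\xi\omega_X=i\dbar h$.

\begin{maintheorem}\label{thm:A}
Let $p:X\to B$ be a fibration, locally of class $\mathcal C$, and let $\mu$ be a semipositive measure on $X$. Let $\zeta$ be a holomorphic vector field on $B$ that is null for $p_*\mu$, with divergence $f$.
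\begin{enumerate}
\item Locally over $B$, the field $\zeta$ lifts to a holomorphic vector field $\xi$ on $X$ that is null for $\mu$, with divergence $f\circ p$. One has $\iota_\xi S=0$ for every current $S$ on $X_\reg$ with $0\leq S\leq\Ric\mu$.
\item If $X$ carries a K\"ahler form, then $\zeta$ has exactly one null Hamiltonian lift, defined on all of $X$. The resulting map $\zeta\mapsto\xi$ is $\cO_B$-linear and preserves Lie brackets.
\end{enumerate}
\end{maintheorem}

Conversely, a null field on $X$ projects to a null field on $B$. So the holomorphic kernel of $\Ric(p_*\mu)$ is exactly the image of that of $\Ric\mu$. When all directions are null, we obtain the equality case.

\begin{maintheorem}\label{thm:B}
Let $p$ and $\mu$ be as in Theorem~\ref{thm:A}. Suppose that $B$ is smooth and that $p_*\mu=e^{-F}d\lambda$ in local coordinates, with $F$ pluriharmonic. Then every $b\in B$ has a neighbourhood $D$ and a biholomorphism
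\[
 \Phi:X_b\times D\longrightarrow p^{-1}(D)\quad\text{over }D,
 \qquad \Phi^*\mu=\mu_b\otimes p_*\mu,
\]
where $\mu_b$ is a semipositive probability measure on the normal space $X_b$. If $X$ is K\"ahler, then $p$ is the flat bundle defined by a representation $\pi_1(B)\to\operatorname{Aut}(X_b,\mu_b)$.
\end{maintheorem}

We assume neither that $p$ is flat or submersive nor that $K_X$ is $\mathbb Q$-Cartier. The absence of degenerate fibres is part of the conclusion. The case of a compact K\"ahler manifold times a strip, with $\mu$ invariant under imaginary translations, is \cite[Theorem~A]{LSWZ26}; see Corollary~\ref{cor:strip}. The class $\mathcal C$ condition, normality, connectedness of the fibres and local finiteness of $\mu$ are all needed (Section~\ref{sec:examples}).

\begin{remark}
Local triviality is known under other hypotheses. For log Calabi--Yau fibrations see \cite{Amb05,CGP23}, and for nef anticanonical bundles see \cite{Cao19,CH19,MWWZ25}. A nef anticanonical bundle need not carry a psh metric of finite volume, so Theorem~\ref{thm:B} does not contain the latter results.
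\end{remark}

\vspace{0.3cm}
Theorem~\ref{thm:A} comes from a statement about an arbitrary line bundle. Let $(Y,\omega_0)$ be a K\"ahler manifold and let $q=(t_1,\dots,t_m):Y\to\Omega$ be a proper holomorphic map to an open subset of $\C^m$. Let $L$ be a line bundle on $Y$ with a singular metric $e^{-\phi}$, $\ddc\phi\geq0$. Put
\[
 G=K_Y\otimes L,\qquad \mathcal F=q_*\bigl(G\otimes\cI(\phi)\bigr).
\]
Two sections $U,V$ of $G$ define a measure $\{U,V\}$, locally equal to $U\bar Ve^{-\phi}d\lambda$. For a section $\sigma=\sum\sigma^a\partial/\partial y_a$ of $T_Y\otimes G$, that is, an $L$-valued form of bidegree $(\dim Y-1,0)$, we put $\{\dbar h,\sigma\}=\sum_a\{\partial h/\partial\bar y_a,\sigma^a\}$.

\begin{maintheorem}\label{thm:C}
For $U_0,U_1,\dots,U_m\in\mathcal F(\Omega)$ the following are equivalent.
\begin{enumerate}
\item For every local section $V$ of $\mathcal F$, in the sense of distributions,
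\begin{equation}\label{eq:base}
 \sum_{k=1}^m\frac{\partial}{\partial\bar t_k}\,q_*\{V,U_k\}=q_*\{V,U_0\}.
\end{equation}
\item There is $\sigma\in H^0\bigl(Y,T_Y\otimes G\otimes\cI(\phi)\bigr)$ such that $\sigma(t_k)=U_k$ for $1\leq k\leq m$ and
\begin{equation}\label{eq:total}
 \int_Y\{\dbar h,\sigma\}+\{h,U_0\}=0
\end{equation}
for all compactly supported sections $h$ of $G$ with $h,\dbar h\in L^2(e^{-\phi})$.
\end{enumerate}
Every such $\sigma$ satisfies $\iota_\sigma\ddc\phi=0$. Exactly one of them has the property that, locally over $\Omega$, $\iota_\sigma\omega_0=i\dbar g$ with $g\in L^2_\loc(e^{-\phi})$.
\end{maintheorem}

\begin{remark}
Suppose that $q$ is a submersion and $\phi$ is smooth, and write $U_k=u_k\wedge dt$. Then \eqref{eq:base} says that $\sum_kD'_ku_k=u_0$ for the Chern connection of the $L^2$ metric. A holomorphic $u_0$ with this property exists precisely when $\sum_k\partial/\partial t_k\otimes u_k$ lies in the kernel of the Nakano curvature form. Flat sections correspond to $u_0=0$ with a single nonzero $u_k$.

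For smooth data such lifts come from the curvature formula of \cite{Ber09}. The closest singular result is that of Cao--Guenancia--P\u aun \cite[Theorem~A]{CGP21}. For a smooth family over a disc and a metric with analytic singularities, they lift a flat section to a continuous $D'$-closed form, away from the poles of the metric and from a discrete set of fibres. In Theorem~\ref{thm:C} the singularities are arbitrary and the lift is holomorphic on all of $Y$. See \cite{FX26} for curvature kernels of pluricanonical direct images.
\end{remark}

\vspace{0.3cm}
Our application concerns K\"ahler--Einstein currents in big classes \cite{DZ24,DR24}. Let $X$ be a connected normal compact K\"ahler space of dimension $n$. Let $\theta$ be a closed real $(1,1)$-form with smooth local potentials, whose pull-back to a resolution represents a big class of volume $\mathsf V$. Let $\mu$ be a measure that does not charge the singular locus and has quasi-psh local weights on $X_\reg$, with
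\[
 \eta:=\Ric\mu-\theta\geq0\quad\text{on }X_\reg.
\]
For example, $(X,\Delta)$ may be a klt pair with $-(K_X+\Delta)$ big and $\eta=2\pi[\Delta]$. A \emph{normalized solution} is a $\theta$-psh function $\varphi$ such that $T=\theta+\ddc\varphi$ satisfies
\begin{equation}\label{eq:KE}
 \langle T^n\rangle=e^{-\varphi}\mu,\qquad\int_X\langle T^n\rangle=\mathsf V.
\end{equation}
Let $E_\theta$ be the Monge--Amp\`ere energy, normalized so that $E_\theta(u+c)=E_\theta(u)+c$. The Ding functional is \emph{proper} if, for some $\varepsilon,C>0$ and all $u$ with minimal singularities,
\[
 -\log\int_Xe^{-u}d\mu-E_\theta(u)\geq\varepsilon\bigl(\sup_Xu-E_\theta(u)\bigr)-C.
\]

\begin{maintheorem}\label{thm:D}
Let $\varphi_0,\varphi_1$ be normalized solutions, let $(\varphi_s)$ be the weak geodesic between them, and put $T_s=\theta+\ddc\varphi_s$.
\begin{enumerate}
\item Each $\varphi_s$ is a normalized solution. There is a holomorphic vector field $\mathcal V$ on $X$ with $\iota_{\mathcal V}\eta=0$, whose flow $(\Lambda_z)_{z\in\C}$ satisfies
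\[
 \Lambda_z^*\eta=\eta,\qquad \Lambda_z^*T_{s+\Rea z}=T_s\quad\text{whenever }s,\,s+\Rea z\in[0,1].
\]
\item If the Ding functional is proper, then $\varphi_0=\varphi_1$.
\end{enumerate}
\end{maintheorem}

For smooth $X$ this is contained in \cite[Theorems~B and~C]{LSWZ26}; a small-parameter uniqueness theorem is in \cite{DZZ26}. For log Fano pairs, part (i) goes back to \cite{BBEGZ19}.

\vspace{0.3cm}
Here is the plan of the proof. Instead of solving $D'$-equations on the fibres, as in \cite{Ber15,CGP21,LSWZ26}, we work on the total space and never differentiate $\phi$ in the base directions. Condition \eqref{eq:base} produces a section for which H\"ormander's estimate, with a weight pulled back from the base, is an equality. The term usually discarded from the Bochner identity must then be small, and this gives almost holomorphic lifts. The loss of positivity under regularization is harmless, because the minimizers of a monotone family of quadratic forms converge strongly. Finally we correct the lifts to holomorphic ones, bound them over the general point of the base, and cross the bad fibres by the maximum principle.

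Several ingredients are borrowed. H\"ormander's estimate on the total space is used to prove positivity of direct images in \cite{DNWZ23,IMW24}. Parallel holomorphic forms are obtained from a singular Bochner inequality in the hard Lefschetz theorem \cite{DPS01,Wu21}. The normalization of the lift by $\dbar$-exactness comes from \cite{Ber15,LSWZ26}, and the deduction of uniqueness from the equality case follows \cite{Ber15}.

Section~\ref{sec:prelim} contains preliminaries. Sections~\ref{sec:bochner}--\ref{sec:limit} prove Theorem~\ref{thm:C}. Problem~\ref{prob} is solved in Section~\ref{sec:solution}, and Theorem~\ref{thm:D} is proved in Section~\ref{sec:KE}.

\section{Notations and preliminaries}\label{sec:prelim}

\subsection{Vector fields and measures on normal spaces}

We use $\ddc=i\partial\dbar$. Smooth functions on a complex space are defined through local embeddings, and a K\"ahler form has smooth strictly psh local potentials. A holomorphic vector field is a derivation of the structure sheaf. It has a local holomorphic flow \cite{Kau65}, which preserves the regular locus.

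On a normal space, holomorphic functions, holomorphic vector fields and psh functions extend across analytic sets of codimension at least two \cite{GR56,GR84}. A fibration satisfies $p_*\cO_X=\cO_B$.

\begin{lemma}\label{lem:null}
Let $\mu$ be a locally finite measure on a normal space $X$. Assume that it does not charge the singular locus and that locally on $X_\reg$ it equals $e^{-\phi}d\lambda$ with $\phi\in L^1_\loc$. For a holomorphic vector field $\xi$ with local flow $\Phi_z$, the following are equivalent:
\begin{enumerate}
\item $\xi$ is null, with some divergence $f\in\cO(X)$;
\item for some $f\in\cO(X)$ one has $\Phi_z^*\mu=|e^{A_z}|^2\mu$, where $A_z=\int_0^zf\circ\Phi_r\,dr$;
\item $\iota_\xi\Ric\mu=0$ on $X_\reg$.
\end{enumerate}
The function $f$ is the same in \textup{(i)} and \textup{(ii)}. If these conditions hold and $0\leq S\leq\Ric\mu$, then $\iota_\xi S=0$.
\end{lemma}

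\begin{proof}
For a real test function $\chi$ put $\chi_z=(\chi\circ\Phi_z)|e^{A_z}|^2$. Since $\xi A_z=f\circ\Phi_z-f$, we have $\partial_z\chi_z=\xi\chi_z+f\chi_z$. Thus (i) and (ii) both say that $\int\chi_z\,d\mu$ is independent of $z$.

In a chart of $X_\reg$, condition (ii) reads $\phi\circ\Phi_z=\phi+\log|\det D\Phi_z|^2-2\Rea A_z$. This is the integrated form of the distributional identity $\xi\phi=\sum_a\partial_a\xi^a-f$. Since $\iota_\xi\ddc\phi=i\dbar(\xi\phi)$, condition (iii) says that the function $f$ defined on $X_\reg$ by this identity is holomorphic. It then extends to $X$, so (ii) and (iii) are equivalent.

Finally, $0\leq S(\xi,\bar\xi)\leq\Ric\mu(\xi,\bar\xi)=0$. The Cauchy--Schwarz inequality for the positive current $S$ gives $\iota_\xi S=0$.
\end{proof}

\subsection{\texorpdfstring{Regularization and closed range}{Regularization and closed range}}

Let $Y,\omega_0,L,\phi$ be as in Theorem~\ref{thm:C}. The ideal $\cI(\phi)$ is coherent \cite{Nad90}. Demailly's regularization theorem \cite[Th\'eor\`eme~9.1]{Dem82} gives, on a neighbourhood of any compact subset of $Y$, smooth metrics $\phi_j\searrow\phi$ on $L$ and continuous functions $\lambda_j$ such that
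\begin{equation}\label{eq:reg}
 \ddc\phi_j\geq-\lambda_j\omega_0,\qquad0\leq\lambda_j\leq C,\qquad\lambda_j\to0\ \text{almost everywhere}.
\end{equation}

We write $L^2_\loc(\phi)$ for the Fr\'echet space of sections, or forms, of a vector bundle that are locally square integrable against $e^{-\phi}$. Its topology is finer than that of $L^2_\loc$. We use two facts on coherent sheaves. The sections of a coherent subsheaf of a vector bundle are closed under locally uniform convergence \cite{GR84}. On a holomorphically convex manifold, the cohomology groups of a coherent sheaf are Hausdorff \cite{Pri71}; see also \cite[\S2]{CDM17}. The following consequence is standard.

\begin{lemma}\label{lem:closed}
Let $M\subset Y$ be a holomorphically convex open set and let $W$ be a holomorphic vector bundle on $M$.
\begin{enumerate}
\item If sections $s_j\in H^0(M,W\otimes\cI(\phi))$ converge locally uniformly, then the limit lies in the same space and the convergence holds in $L^2_\loc(\phi)$.
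\item The space of forms $\dbar s$, where $s$ is a section of $W$ and $s,\dbar s\in L^2_\loc(\phi)$, is closed in $L^2_\loc(\phi)$.
\item If $s_j\in L^2_\loc(\phi)$ and $\dbar s_j\to0$ in $L^2_\loc(\phi)$, there are $s_j'\in H^0(M,W\otimes\cI(\phi))$ with $s_j-s_j'\to0$ in $L^2_\loc(\phi)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The two topologies in (i) are comparable Fr\'echet topologies on $H^0(M,W\otimes\cI(\phi))$, so they coincide by the open mapping theorem.

For (ii), take a locally finite cover of $M$ by small coordinate balls $O_a$. For a $\dbar$-closed $(0,1)$-form $\alpha\in L^2_\loc(\phi)$, H\"ormander's theorem \cite{Hor65} gives solutions of $\dbar u_a=\alpha$ in $L^2(O_a,e^{-\phi})$ that depend linearly and continuously on $\alpha$. The cocycle $(u_a-u_b)$ of $W\otimes\cI(\phi)$ is a coboundary if and only if $\alpha=\dbar s$ with $s\in L^2_\loc(\phi)$. The coboundaries are closed because $H^1(M,W\otimes\cI(\phi))$ is Hausdorff.

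Part (iii) follows from (ii) and the open mapping theorem.
\end{proof}

\section{A Bochner inequality for singular weights}\label{sec:bochner}

We keep the setting of Theorem~\ref{thm:C} until the end of Section~\ref{sec:limit}. Fix a ball $\B\Subset\Omega$. After a translation and a dilation it is the unit ball. Put
\[
 M=q^{-1}(\B),\qquad\rho=1-|t|^2,\qquad\psi=-4\log\rho,\qquad\omega=\omega_0+\ddc\psi.
\]
The manifold $M$ is holomorphically convex. The metric $\omega$ is complete on $M$, since $\psi$ is an exhaustion and $i\partial\psi\wedge\dbar\psi\leq4\omega$. Subscripts $k,\bar l$ on functions of $t$ denote derivatives. We have
\begin{equation}\label{eq:psi}
 e^{-\psi}=\rho^4,\qquad\psi_k=O(\rho^{-1}),\qquad4\,\mathrm{Id}\leq(\psi_{k\bar l})\leq C\rho^{-2}\,\mathrm{Id}.
\end{equation}

For sections of $G$ put $(U,V)=\int_M\{U,V\}e^{-\psi}$. We extend this product and its norm $\|\cdot\|$ to $G$-valued tensors by means of $\omega$. Let $\mathcal D$ be the Hilbert space of sections $h$ with $\|h\|+\|\dbar h\|<\infty$. For a section $\sigma$ of $T_M\otimes G$ put $\sigma^\flat=-i\,\iota_\sigma\omega$. This identifies $T_M\otimes G$ isometrically with the bundle of $G$-valued $(0,1)$-forms, and
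\[
 (\dbar h,\sigma^\flat)=\int_M\{\dbar h,\sigma\}e^{-\psi}.
\]
Write $dq(\sigma)=(\sigma(t_1),\dots,\sigma(t_m))$. For $m$-tuples of sections of $G$ put
\[
 [\mathbf A,\mathbf A']=\int_M\sum_{k,l}\psi_{k\bar l}\{A_k,A'_l\}e^{-\psi},\qquad[\mathbf A]^2=[\mathbf A,\mathbf A].
\]

\begin{proposition}\label{prop:bochner}
Let $w$ be a section of $G$ with $\|w\|<\infty$, and let $\delta>0$. Let $g=g_\delta$ be the minimizer on $\mathcal D$ of
\[
 I(g)=\|w-\delta g\|^2+\delta\|\dbar g\|^2.
\]
Put $a_\delta=w-\delta g_\delta$ and define $\sigma_\delta$ by $\sigma_\delta^\flat=\dbar g_\delta$. Then
\begin{gather}
 \int_M\{\dbar h,\sigma_\delta\}e^{-\psi}=(h,a_\delta)\qquad\text{for all }h\in\mathcal D,\label{eq:euler}\\
 \|\dbar\sigma_\delta\|^2+[dq(\sigma_\delta)]^2\leq\|a_\delta\|^2.\label{eq:bochner}
\end{gather}
If $w$ is orthogonal to all holomorphic sections of finite norm, then $\|a_\delta-w\|\to0$ as $\delta\to0$.
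\end{proposition}

\begin{proof}
The minimizer exists and is unique by the projection theorem, and \eqref{eq:euler} is its Euler--Lagrange equation. In Steps 1 and 2 we fix $\delta$ and omit it from the subscripts. A subscript $j$ refers to the same objects formed with the weights $\phi_j$ of \eqref{eq:reg}, and with the same $w$. The norms $\|\cdot\|_j$ increase to $\|\cdot\|$.

\emph{Step 1: Strong convergence of the minimizers.}
This is the usual monotone convergence argument for quadratic forms; compare \cite{Sim78}. The numbers $I_j(g_j)$ increase to a limit $c\leq I(g)$. So for each $j_0$ the sequences $g_j$ and $\dbar g_j$, $j\geq j_0$, are bounded for $\|\cdot\|_{j_0}$. A diagonal subsequence has a weak limit $g_\infty$ with $I_{j_0}(g_\infty)\leq c$ for every $j_0$. By monotone convergence $g_\infty\in\mathcal D$ and $I(g_\infty)\leq c$. Hence $c=I(g)$. Since $g_j$ minimizes the quadratic functional $I_j$, we get
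\begin{equation}\label{eq:strong}
 \delta^2\|g-g_j\|_j^2+\delta\|\dbar g-\dbar g_j\|_j^2=I_j(g)-I_j(g_j)\leq I(g)-I_j(g_j)\longrightarrow0.
\end{equation}
Thus $\|\sigma_j-\sigma\|_j\to0$ and $\|a_j\|_j\to\|a\|$.

\emph{Step 2: The Bochner inequality.}
View $\alpha=\gamma^\flat$ as an $L$-valued $(\dim Y,1)$-form. If it is smooth with compact support, the Bochner--Kodaira identity reads
\[
 \|\dbar_j^*\alpha\|_j^2+\|\dbar\alpha\|_j^2=\|\dbar\gamma\|_j^2+\int_M\sum_{a,b}\frac{\partial^2(\phi_j+\psi)}{\partial y_a\partial\bar y_b}\{\gamma^a,\gamma^b\}_j\,e^{-\psi}.
\]
By \eqref{eq:reg} and $\omega_0\leq\omega$, this gives
\[
 \|\dbar\gamma\|_j^2+[dq(\gamma)]_j^2\leq\|\dbar_j^*\alpha\|_j^2+\|\dbar\alpha\|_j^2+\|\lambda_j^{1/2}\gamma\|_j^2.
\]
As $\omega$ is complete and $\lambda_j$ is bounded, the inequality extends by density to all $\alpha\in\operatorname{Dom}\dbar\cap\operatorname{Dom}\dbar_j^*$. The form $\alpha=\dbar g_j$ is closed, and $\dbar_j^*\alpha=a_j$ by the Euler--Lagrange equation. Therefore
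\[
 \|\dbar\sigma_j\|_j^2+[dq(\sigma_j)]_j^2\leq\|a_j\|_j^2+\|\lambda_j^{1/2}\sigma_j\|_j^2.
\]
By \eqref{eq:strong} and dominated convergence,
\[
 \|\lambda_j^{1/2}\sigma_j\|_j\leq C^{1/2}\|\sigma_j-\sigma\|_j+\|\lambda_j^{1/2}\sigma\|\longrightarrow0.
\]
Weak lower semicontinuity now gives $\|\dbar\sigma\|_{j_0}^2+[dq(\sigma)]_{j_0}^2\leq\|a\|^2$ for every $j_0$. Letting $j_0\to\infty$ proves \eqref{eq:bochner}.

\emph{Step 3: The limit $\delta\to0$.}
Put $v_\delta=\delta g_\delta=w-a_\delta$. The inequality $I(g_\delta)\leq I(0)$ says that
\[
 \|v_\delta\|^2+\delta^{-1}\|\dbar v_\delta\|^2\leq2\Rea(v_\delta,w).
\]
So $v_\delta$ is bounded and $\dbar v_\delta\to0$. Every weak limit of $v_\delta$ is holomorphic, hence orthogonal to $w$. The right-hand side therefore tends to zero, and so does $\|v_\delta\|$.
\end{proof}

\section{Almost holomorphic lifts and uniform estimates}\label{sec:lifts}

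\subsection{Equality in H\"ormander's estimate}

In the next proposition $U_0$ is not required to be holomorphic. This will be used in Section~\ref{sec:KE}.

\begin{proposition}\label{prop:defect}
Let $\bU=(U_1,\dots,U_m)\in\mathcal F(\Omega)^m$, and let $U_0$ be a measurable section of $G$ with $\int_M\{U_0,U_0\}<\infty$. Assume that \eqref{eq:base} holds on $\B$ for all $V\in\mathcal F(\B)$. Apply Proposition~\ref{prop:bochner} to
\[
 w=\sum_{k=1}^m\psi_kU_k-U_0.
\]
Then $\|a_\delta-w\|\to0$, the number $(U_0,w)$ is real, and
\begin{equation}\label{eq:defect}
 \limsup_{\delta\to0}\Bigl(\|\dbar\sigma_\delta\|^2+[dq(\sigma_\delta)-\bU]^2\Bigr)\leq-(U_0,w).
\end{equation}
If $U_0$ is holomorphic, the right-hand side is zero.
\end{proposition}

\begin{proof}
Put $w_0=\sum\psi_kU_k$. By \eqref{eq:psi}, we have $w_0\in\mathcal D$ and $[\bU]<\infty$. Test \eqref{eq:base} against $\chi e^{-\psi}$, where $\chi\in C_c^\infty(\B)$. This gives
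\begin{equation}\label{eq:test}
 (\chi V,w)=\int_M\sum_l\chi_{\bar l}\{V,U_l\}e^{-\psi}.
\end{equation}
Choose cut-off functions $0\leq\chi_\varepsilon\leq1$ in $C_c^\infty(\B)$, equal to $1$ on $\{\rho\geq\varepsilon\}$, with $|d\chi_\varepsilon|\leq C/\rho$.

Take $\chi=\chi_\varepsilon$ and $V$ holomorphic of finite norm. The right-hand side of \eqref{eq:test} is then $O(\varepsilon\|V\|)$, by \eqref{eq:psi} and the Cauchy--Schwarz inequality. Hence $(V,w)=0$, and Proposition~\ref{prop:bochner} gives $a_\delta\to w$.

Next take $\chi=\chi_\varepsilon\psi_k$ and $V=U_k$, and sum over $k$. The terms containing $d\chi_\varepsilon$ are $O(\varepsilon^2)$. In the limit,
\begin{equation}\label{eq:w0w}
 (w_0,w)=[\bU]^2,\qquad\text{and hence}\qquad\|w\|^2=[\bU]^2-(U_0,w).
\end{equation}

Since $\dbar w_0=\sum\psi_{k\bar l}U_k\,d\bar t_l$, equation \eqref{eq:euler} with $h=w_0$ gives $[\bU,dq(\sigma_\delta)]=(w_0,a_\delta)$. Combining this with \eqref{eq:bochner}, we obtain
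\[
 \|\dbar\sigma_\delta\|^2+[dq(\sigma_\delta)-\bU]^2\leq\|a_\delta\|^2-2\Rea(w_0,a_\delta)+[\bU]^2.
\]
By \eqref{eq:w0w}, the right-hand side tends to $\|w\|^2-[\bU]^2=-(U_0,w)$. If $U_0$ is holomorphic, it is orthogonal to $w$.
\end{proof}

\subsection{Correction to holomorphic sections}

Assume now condition (i) of Theorem~\ref{thm:C}. Fix a sequence $\delta_j\to0$. From here on, $g_j,\sigma_j,a_j$ stand for $g_{\delta_j},\sigma_{\delta_j},a_{\delta_j}$. Proposition~\ref{prop:defect} and \eqref{eq:psi} give
\begin{equation}\label{eq:almost}
 \|\dbar\sigma_j\|\to0,\qquad\|\sigma_j(t_k)-U_k\|\to0,\qquad\|a_j-w\|\to0.
\end{equation}
We have no bound on $\sigma_j$ itself yet. To obtain one, we must retain the information that $\sigma_j^\flat$ is exact.

Let $W$ be the smooth bundle $(T_M\otimes G)\oplus G$ with the operator
\[
 \dbar_W(\sigma,g)=(\dbar\sigma,\ \dbar g-\sigma^\flat).
\]
If $\omega=\ddc P$ locally, the change of frame $(\sigma,g)\mapsto(\sigma,g-\sigma(P))$ turns $\dbar_W$ into the standard operator. So $W$ is a holomorphic vector bundle, and its projection to $T_M\otimes G$ is holomorphic. Up to the twist by $G$, it is the familiar extension of $T_M$ defined by the K\"ahler class; see for example \cite{GW20}.

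We have $\dbar_W(\sigma_j,g_j)=(\dbar\sigma_j,0)\to0$. By Lemma~\ref{lem:closed}(iii), there are holomorphic sections $(\sigma_j',g_j')$ of $W\otimes\cI(\phi)$ on $M$ with
\begin{equation}\label{eq:close}
 \sigma_j-\sigma_j'\longrightarrow0\quad\text{in }L^2_\loc(\phi).
\end{equation}

\subsection{The uniform bound}

\begin{lemma}\label{lem:bound}
The holomorphic sections $\sigma_j'$ are locally uniformly bounded on $M$.
\end{lemma}

\begin{proof}
We treat each component of $M$ separately, so we may assume that $M$ is connected. Then $Z=q(M)$ is an irreducible analytic subset of $\B$, of some dimension $d$. On $Z$, let $\mathcal H$ be the image of
\[
 q_*\bigl(W\otimes\cI(\phi)\bigr)\longrightarrow q_*(T_M\otimes G).
\]
It is a coherent sheaf, and each $\sigma_j'$ is a section of it. By the theorems of Sard and Grauert, there is a nowhere dense analytic set $Z'\subset Z$ with the following properties. Outside $Z'$, the space $Z$ is smooth, $q$ is a submersion onto $Z$, the sheaf $q_*(T_M\otimes G)$ is locally free and commutes with base change, and $\mathcal H$ is a subbundle of it.

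It suffices to bound $\sigma_j'$ locally on $M\setminus q^{-1}(Z')$. Indeed, the bound then extends across the proper analytic subset $q^{-1}(Z')$, by the maximum principle on small discs whose boundaries avoid it.

Fix a point of $Z\setminus Z'$. Choose affine functions $z_1,\dots,z_d$ of $t$ that form coordinates on $Z$ centred at this point. Scale them so that the ball $D=\{|z|<1\}\subset Z$ is small. Near $\bar D$, the bundle $\mathcal H$ then has a frame $e_1,\dots,e_r$ that lifts to holomorphic sections $(e_i,h_i)$ of $W\otimes\cI(\phi)$. In particular $\dbar h_i=e_i^\flat$. For fixed $j$ write
\[
 \sigma_j'=\sum_if_ie_i,\qquad h=\sum_if_ih_i,
\]
where $f=(f_i)$ is holomorphic near $\bar D$. Then $\dbar h=(\sigma_j')^\flat$.

Put $\beta=1-|z|^2$. Let $\chi=\beta^{2d+2}$ on $q^{-1}(D)$ and $\chi=0$ elsewhere. This is a $C^1$ function with compact support in $M$. Set $N^2=(\chi\sigma_j',\sigma_j')$. In what follows, constants are independent of $j$.

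The $e_i$ are linearly independent on every fibre over $\bar D$, and $e^{-\phi-\psi}$ is locally bounded below. Hence
\begin{equation}\label{eq:gram}
 \int_D\beta^{2d+2}|f|^2\,d\lambda\leq CN^2.
\end{equation}
On the ball with centre $z$ and radius $\beta(z)/4$, the function $\beta$ is comparable to $\beta(z)$. The mean value inequality on this ball and \eqref{eq:gram} give
\begin{equation}\label{eq:mean}
 \sup_D\beta^{2d+1}|f|\leq CN.
\end{equation}

Now apply \eqref{eq:euler} to $\chi h\in\mathcal D$. Since $\chi$ is a function of $t$ on $q^{-1}(D)$, we get
\[
 (\chi\sigma_j',\sigma_j)=(\chi h,a_j)-\sum_k\bigl(\chi_{\bar k}h,\sigma_j(t_k)\bigr).
\]
The sections $a_j$ and $\sigma_j(t_k)$ have bounded norms by \eqref{eq:almost}. The fixed sections $h_i$ have finite norm on $q^{-1}(D)$, and $\chi+\sum|\chi_{\bar k}|\leq C\beta^{2d+1}$. By \eqref{eq:mean}, the right-hand side is at most $CN$ in absolute value. By \eqref{eq:close}, the left-hand side differs from $N^2$ by at most $CN$. Thus $N\leq C$, and \eqref{eq:mean} bounds $f$ locally on $D$.
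\end{proof}

\section{Passage to the limit: proof of Theorem~\ref{thm:C}}\label{sec:limit}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
To see that (ii) implies (i), take $h=\chi(t)V$ in \eqref{eq:total}. Conversely, assume (i).

\emph{Step 1: Existence over $\B$.}
By Lemma~\ref{lem:bound} and Montel's theorem, a subsequence of $\sigma_j'$ converges locally uniformly to a holomorphic section $\sigma$. By Lemma~\ref{lem:closed}(i) and \eqref{eq:close}, $\sigma$ is a section of $T_M\otimes G\otimes\cI(\phi)$, and both $\sigma_j'$ and $\sigma_j$ converge to it in $L^2_\loc(\phi)$. From \eqref{eq:almost} we get $\sigma(t_k)=U_k$.

Let $h\in\mathcal D$ have compact support. Apply \eqref{eq:euler} to $he^\psi$ and let $j\to\infty$:
\[
 \int_M\{\dbar h,\sigma\}+\sum_k\psi_{\bar k}\{h,U_k\}=\int_M\{h,w\}.
\]
As $w=\sum\psi_kU_k-U_0$, this is \eqref{eq:total}.

The forms $\dbar g_j'=(\sigma_j')^\flat$ converge to $\sigma^\flat$. By Lemma~\ref{lem:closed}(ii), $\sigma^\flat=\dbar g$ with $g\in L^2_\loc(\phi)$. Therefore $\iota_\sigma\omega_0=i\dbar(g-\sigma(\psi))$, so $\sigma$ has the required exactness property.

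\emph{Step 2: Uniqueness and gluing.}
Let $\kappa$ be the difference of two solutions with the exactness property. Then $\kappa(t_k)=0$, and locally over $\Omega$ we have $\iota_\kappa\omega_0=i\dbar g$ with $g\in L^2_\loc(\phi)$. Subtract the two identities \eqref{eq:total} for $h=\chi(t)g$, where $\chi\geq0$ has small compact support. The term with $\dbar\chi$ vanishes because $\kappa(t_k)=0$, and we obtain
\[
 \int_Y\chi\,|\kappa|^2_{\omega_0}e^{-\phi}=0.
\]
Thus $\kappa=0$. So the solutions over different balls glue, and \eqref{eq:total} holds on $Y$ by a partition of unity on $\Omega$.

\emph{Step 3: Nullity.}
Work in a chart that trivializes $G$. The function $e^{\phi/2}$ is locally bounded and psh, so it lies in $W^{1,2}_\loc$. That is, $e^\phi|\dbar\phi|^2\in L^1_\loc$. Hence $h=\chi e^\phi$ is admissible in \eqref{eq:total} for every test function $\chi$ in the chart. This choice gives the distributional identity
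\[
 \sigma(\phi)=\sum_a\frac{\partial\sigma^a}{\partial y_a}-U_0.
\]
The right-hand side is holomorphic, so $\iota_\sigma\ddc\phi=i\dbar\bigl(\sigma(\phi)\bigr)=0$.
\end{proof}

\section{Solution to Problem~\ref{prob}}\label{sec:solution}

\subsection{Semipositive measures on a modification}

Let $\pi:Y\to X$ be a proper modification of a normal space by a manifold. It is an isomorphism outside an analytic subset of $X$ of codimension at least two. We write $\pi^*\mu$ for the measure on $Y$ that agrees with $\mu$ where $\pi$ is an isomorphism and has no mass elsewhere.

\begin{lemma}\label{lem:modification}
Let $\mu$ be a semipositive measure on $X$. There are an effective $\pi$-exceptional divisor $E$ and a psh metric $\phi$ on $L=K_Y^{-1}\otimes\cO(E)$ such that the canonical section $U$ of $G=\cO(E)$ satisfies $\{U,U\}=\pi^*\mu$. Moreover,
\[
 \pi_*\bigl(G\otimes\cI(\phi)\bigr)=\cO_X\cdot U.
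\]
\end{lemma}

\begin{proof}
Near a point of $X$, choose holomorphic functions $x_1,\dots,x_N$, $N=\dim X$, such that $dx=dx_1\wedge\dots\wedge dx_N\not\equiv0$. The function $u=\log(|dx|^2/\mu)$ is psh on the regular locus, so it extends as a psh function. Write $\pi^*dx=J\,dy$ in a chart of $Y$. Up to a constant, the weight of $\pi^*\mu$ is $u\circ\pi-\log|J|^2$.

Apply Siu's decomposition \cite{Siu74} to $\ddc(u\circ\pi)$. It shows that $\Ric\pi^*\mu$ is locally a positive current plus $2\pi\sum c_\Gamma[\Gamma]$, where $\Gamma$ runs over the components of $\{J=0\}$. The real number $c_\Gamma$ is the generic coefficient of $\Ric\pi^*\mu$ along $\Gamma$, so it does not depend on the choices. If $\Gamma$ is not exceptional, then $c_\Gamma\geq0$ because $\Ric\mu\geq0$.

Let $E=\sum e_\Gamma\Gamma$, the sum being over the exceptional divisors, with integers $e_\Gamma\geq\max(0,-c_\Gamma)$. Define $\phi$ locally as the weight of $\pi^*\mu$ plus $\log|U|^2$. Then $\ddc\phi\geq0$ and $\{U,U\}=\pi^*\mu$. This measure is locally finite, so $U$ is a section of $G\otimes\cI(\phi)$. Finally, $\pi_*\cO(E)=\cO_X\cdot U$ by normality.
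\end{proof}

\subsection{Proof of Theorem~\ref{thm:A}}

\begin{proof}[Proof of \textup{(i)}]
Shrink $B$ so that it is a closed analytic subset of an open set $\Omega\subset\C^m$, and so that $X$ has a K\"ahler modification $\pi:Y\to X$. Put $q=p\circ\pi:Y\to\Omega$, and take $L,\phi,U$ from Lemma~\ref{lem:modification}. Since $p_*\cO_X=\cO_B$, the local sections of $\mathcal F$ are the sections $V=vU$ with $v\in\cO_B$. Set
\[
 U_k=\zeta(t_k)\,U,\qquad U_0=fU.
\]
Tested against $\chi$, condition \eqref{eq:base} becomes
\[
 \int_B(\bar\zeta\chi+\bar f\chi)\,v\,d(p_*\mu)=0.
\]
This is the conjugate of \eqref{eq:null} for $\zeta$ and the test function $\bar\chi\bar v$. So Theorem~\ref{thm:C} applies and yields $\sigma$.

The quotient $\xi=\sigma/U$ is a holomorphic vector field on $Y\setminus E$. It therefore defines a vector field on $X$ outside a set of codimension at least two, and this field extends to $X$. It lifts $\zeta$, because $\xi(t_k)=\zeta(t_k)$.

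For $\chi\in C_c^\infty(X)$, take $h=(\bar\chi\circ\pi)U$ in \eqref{eq:total} and conjugate. We get $\int(\xi\chi+f\chi)\,d\mu=0$, so $\xi$ is null with divergence $f\circ p$. The last assertion is in Lemma~\ref{lem:null}.
\end{proof}

\begin{proof}[Proof of \textup{(ii)}]
Over a small open subset of $B$, take for $\pi$ a resolution obtained by finitely many blow-ups with centres over the singular locus. For a suitable exceptional divisor $A$, a suitable smooth metric on $\cO(A)$ and small $\varepsilon>0$, the form
\[
 \omega_0=\pi^*\omega_X+\ddc u,\qquad u=\varepsilon\log|s_A|^2,
\]
extends from $\pi^{-1}(X_\reg)$ to a K\"ahler form on $Y$. Choose $\sigma$ with $\iota_\sigma\omega_0=i\dbar g$. Then on $X_\reg$,
\[
 \iota_\xi\omega_X=i\dbar h,\qquad h=g/U-\xi u.
\]
If $P$ is a local potential of $\omega_X$, then $h-\xi P$ is holomorphic on the regular locus and so extends. Hence $h$ is smooth on $X$, and $\xi$ is Hamiltonian.

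Let $\kappa$ be the difference of two null Hamiltonian lifts. It is vertical and null. Its divergence comes from $B$, and testing \eqref{eq:null} with functions from $B$ shows that it vanishes. Write $\iota_\kappa\omega_X=i\dbar h$, and apply \eqref{eq:null} to $(\chi\circ p)\bar h$ with $\chi\geq0$. This gives
\[
 \int(\chi\circ p)\,|\kappa|^2_{\omega_X}\,d\mu=0,
\]
so $\kappa=0$. Hence the local lifts glue.

Let $\xi_1,\xi_2$ be null Hamiltonian lifts, with divergences $f_i$ and Hamiltonians $h_i$. For $v\in\cO_B$, the field $v\xi_1$ has divergence $vf_1+\xi_1v$ and Hamiltonian $vh_1$. Using \eqref{eq:null} twice shows that $[\xi_1,\xi_2]$ is null, with divergence $\xi_1f_2-\xi_2f_1$. It has Hamiltonian $\xi_1h_2-\xi_2h_1$, because
\[
 \xi_1h_2-\xi_2h_1-[\xi_1,\xi_2]P=\xi_1(h_2-\xi_2P)-\xi_2(h_1-\xi_1P)
\]
is holomorphic. Linearity and compatibility with brackets now follow from uniqueness.
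\end{proof}

\subsection{Proof of Theorem~\ref{thm:B}}

\begin{proof}
Near $b$ write $F=2\Rea H$ with $H$ holomorphic. Replace the first coordinate by a primitive of $e^{-H}$ with respect to it. We then have coordinates centred at $b$, on a polydisc $D$, in which $p_*\mu=d\lambda$. By Theorem~\ref{thm:A}, after shrinking $D$, each $\partial/\partial t_k$ has a lift $\xi_k$ with divergence zero. Since $p$ is proper, the flow $\Phi^k_z$ of $\xi_k$ exists as long as the corresponding translation stays in $D$. It preserves $\mu$ by Lemma~\ref{lem:null}.

Give $X_b$ its reduced structure and put
\[
 \Phi(x,t)=\Phi^m_{t_m}\circ\dots\circ\Phi^1_{t_1}(x),\qquad(x,t)\in X_b\times D.
\]
This map is biholomorphic onto $p^{-1}(D)$. Its inverse sends $y$ to $\bigl(\Phi^1_{-t_1}\circ\dots\circ\Phi^m_{-t_m}(y),t\bigr)$, where $t=p(y)$. In particular $X_b$ is normal and $p$ is a submersion on $X_\reg$.

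Restricting the psh weights of $\mu$ to the fibres defines fibre measures $\mu_t$, a priori possibly infinite. Two psh functions that agree almost everywhere agree everywhere. So $\Phi^k_z$, which preserves $\mu$ and covers a translation, carries each $\mu_t$ to the measure on the image fibre. Therefore $\Phi(\cdot,t)^*\mu_t=\mu_b$ for all $t$, and $\Phi^*\mu=\mu_b\otimes d\lambda$ by Fubini's theorem. Since $p_*\mu=d\lambda$, the measure $\mu_b$ has mass one.

If $X$ is K\"ahler, note that every local holomorphic vector field on $B$ is null. Theorem~\ref{thm:A}(ii) then defines a flat holomorphic connection on $p$. With these lifts, $\Phi$ is its parallel transport. The holonomy is the required representation.
\end{proof}

\begin{corollary}\label{cor:strip}
Let $X$ be a connected normal compact K\"ahler space and let $S=I+i\mathbb R$ be a strip. Let $\mu$ be a semipositive measure on $X\times S$ that is invariant under imaginary translations. Suppose that its image on $S$ is $e^{-F}d\lambda$ with $F$ affine in $\Rea\tau$. Then there is a holomorphic vector field $\mathcal V$ on $X$ such that $\partial/\partial\tau+\mathcal V$ annihilates $\Ric\mu$ and its complex flow preserves $e^F\mu$.
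\end{corollary}

\begin{proof}
The measure $e^F\mu$ is semipositive and has image $d\lambda$. Use the product K\"ahler form. The null Hamiltonian lift of $\partial/\partial\tau$ has divergence zero and has the form $\partial/\partial\tau+\mathcal V_\tau$, with $\mathcal V_\tau$ holomorphic in $\tau$. By uniqueness it is invariant under imaginary translations. Hence $\mathcal V_\tau$ is constant.
\end{proof}

For smooth $X$ this is \cite[Theorem~A]{LSWZ26}, whose vector field is $2\mathcal V$.

\subsection{Necessity of the hypotheses}\label{sec:examples}

\emph{The class $\mathcal C$ condition.}
It is not enough that every fibre be K\"ahler. Let $X\to\C$ be the family of tori $\C^2/\Gamma_t$, where $\Gamma_t$ is generated by $(1,0)$, $(i,0)$, $(0,1)$ and $(t,i)$. Let $\mu$ be Lebesgue measure. Then $\Ric\mu=0$, and all fibres have volume one.

A holomorphic lift $\partial/\partial t+\mathcal V(z,t)$ would satisfy $\mathcal V(z+\gamma(t),t)=\mathcal V(z,t)+\gamma'(t)$ for each generator $\gamma$. Its $z$-derivatives would be periodic, so it would be affine in $z$, with a complex linear part $A$ such that $A\gamma=\gamma'$. The generators $(1,0)$ and $(0,1)$ force $A=0$, which contradicts $A(t,i)=(1,0)$.

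\smallskip
\emph{Normality.}
Let $D$ be a small disc around $2$. In $\mathbb P^1\times D$, identify the section $0$ with $\infty$ and the section $1$ with $t$. The image of $\omega_{\mathrm{FS}}\otimes d\lambda$ has psh weights on the regular locus and constant fibre mass. But the fibres are nodal curves with varying modulus.

\smallskip
\emph{Connected fibres.}
Over the same disc take two copies of $D$, with the measures $(1+|t|^2)^{-1}d\lambda$ and $|t|^2(1+|t|^2)^{-1}d\lambda$. Both have strictly positive Ricci form, while their sum is $d\lambda$.

\smallskip
\emph{Local finiteness.}
In $\mathbb P^1_z\times\C_t$, blow up the origin. Then blow up the point $(u,t)=(1,0)$ in the chart $z=ut$. The discrepancies of the two exceptional curves are $1$ and $2$, and $t$ vanishes to order one on each. So $\mu=|t|^{-4}\omega_{\mathrm{FS}}\otimes d\lambda$ has psh weights on the resulting surface, and all fibres over $t\neq0$ have finite mass.

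The field $t\,\partial/\partial t$ annihilates $\Ric(p_*\mu)=4\pi\delta_0$. Over $t\neq0$, the only lift that annihilates $\Ric\mu$ is the product lift. In the chart it equals $t\,\partial/\partial t-u\,\partial/\partial u$. It does not vanish at $(1,0)$, so it has a pole on the second exceptional curve.

\section{Application of Theorem~\ref{thm:A}: proof of Theorem~\ref{thm:D}}\label{sec:KE}

\subsection{Convexity}

We need a case of the positivity theorem of \cite{BP08,Cao17}. It follows quickly from Proposition~\ref{prop:defect}, so we include the proof.

\begin{lemma}\label{lem:convex}
Let $p:X\to B\subset\C$ be a fibration, locally of class $\mathcal C$, onto a domain. Let $\mu$ be a semipositive measure with $p_*\mu=e^{-F}d\lambda$, where $F$ is locally Lipschitz. Then $F$ is subharmonic.
\end{lemma}

\begin{proof}
Take $Y$ and $U$ as in the proof of Theorem~\ref{thm:A}. Condition \eqref{eq:base} holds for $U_1=U$ and $U_0=-F_tU$. For Lipschitz functions $\chi$ with compact support put
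\[
 \ell(\chi)=-\int F_t\,\frac{\partial}{\partial\bar t}\bigl(\chi e^{-F}\bigr)\,d\lambda.
\]
With $w=(\psi_t+F_t)U$, we have $-(U_0,w)=\ell(\rho_+^4)$. So \eqref{eq:defect}, applied on every small disc, shows that $\ell$ is nonnegative on the translates and dilates of $\rho_+^4$ supported in such discs.

The functional $\ell$ is continuous for the $W^{1,1}$ norm on functions with support in a fixed compact set. A nonnegative Lipschitz function is a $W^{1,1}$ limit of its convolutions with normalized dilates of $\rho_+^4$. Hence $\ell(\chi)\geq0$ for all Lipschitz $\chi\geq0$ with small support. Replacing $\chi$ by $\chi e^F$ gives $F_{t\bar t}\geq0$.
\end{proof}

\begin{remark}
In this situation \eqref{eq:defect} is also a stability estimate. Its right-hand side is $\int F_{t\bar t}\,e^{-\psi-F}$. Thus the defect in the Pr\'ekopa inequality controls, on $Y$, the failure of $\partial/\partial t$ to lift holomorphically.
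\end{remark}

\subsection{Proof of Theorem~\ref{thm:D}}

Fix a K\"ahler resolution $\pi:Y\to X$ that is an isomorphism over $X_\reg$. It identifies $\theta$-psh functions with $\pi^*\theta$-psh functions, and all pluripotential notions are taken on $Y$. We use the following facts.
\begin{enumerate}[label=\textup{(\alph*)}]
\item A potential of full mass whose Monge--Amp\`ere measure has an $L^r$ density, $r>1$, has minimal singularities \cite[Theorems~A and~B]{BEGZ10}.
\item The weak geodesic between potentials with minimal singularities is a subgeodesic, satisfies $|\varphi_s-\varphi_{s'}|\leq C|s-s'|$, and $E_\theta$ is affine along it \cite[Lemma~3.1 and Theorem~3.12]{DDL18}.
\item For $u,v$ with minimal singularities, the concavity of $E_\theta$ gives \cite[\S2]{BBGZ13}
\[
 E_\theta(u)-E_\theta(v)\leq\mathsf V^{-1}\int(u-v)\langle(\theta+\ddc v)^n\rangle.
\]
\end{enumerate}

\begin{proof}
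If $\varphi$ is a normalized solution, then $e^{-\varphi}\mu$ is a semipositive measure. By Lemma~\ref{lem:modification}, its density on $Y$ is locally $|U|^2e^{-\phi}$ with $\phi$ psh. By the strong openness theorem \cite{GZ15}, $|U|^2e^{-r\phi}$ is locally integrable for some $r>1$. So the density lies in $L^r$, and $\varphi$ has minimal singularities by (a).

\emph{Step 1: The fibre integral is constant.}
Let $S=(0,1)+i\mathbb R$ and put
\[
 \tilde\mu=e^{-\varphi_{\Rea\tau}}\mu\otimes d\lambda(\tau),\qquad F(s)=-\log\int_Xe^{-\varphi_s}d\mu.
\]
The measure $\tilde\mu$ on $X\times S$ is semipositive, with $\Ric\tilde\mu=(\theta+\ddc_{x,\tau}\varphi)+\eta$. The function $F$ is Lipschitz by (b), so it is convex by Lemma~\ref{lem:convex}. Also $F(0)=F(1)=-\log\mathsf V$.

Put $e=E_\theta(\varphi_1)-E_\theta(\varphi_0)$. By \eqref{eq:KE}, (b) and (c),
\[
 F(s)-F(0)=\frac1{\mathsf V}\int_X(\varphi_s-\varphi_0)\langle T_0^n\rangle+O(s^2)\geq se+O(s^2).
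\]
Thus $F'(0^+)\geq e$. The same argument at the other end gives $F'(1^-)\leq e$. So $F$ is affine with slope $e$. It is therefore constant, and $e=0$.

\emph{Step 2: Transport.}
Apply Corollary~\ref{cor:strip} to $\tilde\mu$, and let $\Lambda$ be the flow of the resulting field $\mathcal V$. Since $0\leq\eta\leq\Ric\tilde\mu$, Lemma~\ref{lem:null} gives $\iota_{\mathcal V}\eta=0$. Cartan's formula then gives $\Lambda_z^*\eta=\eta$ on $X_\reg$. The invariance of $\tilde\mu$ means that
\begin{equation}\label{eq:transport}
 \Lambda_z^*\bigl(e^{-\varphi_{s+\Rea z}}\mu\bigr)=e^{-\varphi_s}\mu.
\end{equation}
This holds at first for almost every $s$. By (b), it then holds whenever $s$ and $s+\Rea z$ lie in $[0,1]$. Taking Ricci currents and subtracting $\eta$, we get $\Lambda_z^*T_{s+\Rea z}=T_s$. Finally,
\[
 \langle T_s^n\rangle=\Lambda_{-s}^*\langle T_0^n\rangle=e^{-\varphi_s}\mu.
\]
This proves (i).

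\emph{Step 3: Uniqueness under properness.}
By \eqref{eq:transport}, the measure $e^{-\varphi_0}\mu$ is invariant under $\Lambda_z$ for imaginary $z$. So we may define $u_s$, for all $s\in\mathbb R$, by
\[
 e^{-u_{\Rea\tau}}\mu=\Lambda_{-\tau}^*\bigl(e^{-\varphi_0}\mu\bigr),\qquad\tau\in\C.
\]
Then $\theta+\ddc u_s=\Lambda_{-s}^*T_0$ on $X_\reg$. Hence $u_s$ has a $\theta$-psh representative on $X$, and it is a normalized solution. For $s\in[0,1]$ we have $u_s=\varphi_s$.

Step 1 shows that $E_\theta$ takes the same value on all normalized solutions. So does the Ding functional. Properness therefore gives $u_s\leq C$ for all $s\in\mathbb R$.

Let $x\in X_\reg$ be a point where the local weight of $\mu$ is finite. The weight of $\Lambda_{-\tau}^*(e^{-\varphi_0}\mu)$ at $x$ is subharmonic in $\tau$, or identically $-\infty$. The same is then true of $\tau\mapsto u_{\Rea\tau}(x)$. This function is bounded above on $\C$, so it is constant. Thus $\varphi_0=\varphi_1$ almost everywhere, and hence everywhere.
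\end{proof}

\end{document}
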